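\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\kk}{\Bbbk}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\wC}{\widetilde{C}}
\newcommand{\hG}{\widehat{G}}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\gr}{gr}
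\DeclareMathOperator{\tr}{tr}

\newtheorem{thi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{The polynomial layers of the stable homology\\ of congruence groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Djament proved that the homology of the congruence groups of a ring without unit is weakly polynomial, and described its top layer in certain degrees. We determine all the layers of the chains on these groups, for every ring and all coefficients, in terms of relative $K$-theory and Tor groups. This gives the optimal increasing bound for the polynomial degree and, rationally, a closed formula in every homological degree. For a number ring $\OO$, we also express the stable mod $p$ cohomology of $SL_k(\OO,p^s)$ in terms of completed cohomology in all degrees, when $p^s\geq4$. The corresponding formula, proposed by Calegari, was known for $\OO=\Z$ in degrees below $p-1$.
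\end{abstract}

\noindent{\em Keywords:} congruence groups, functor homology, polynomial functors, Kan extensions, excision, completed cohomology.

\smallskip
\noindent{\em MSC 2020:} 20J06, 20H05, 18A25, 18F50, 19D55, 11F75.

\tableofcontents

\section*{Introduction}

Let $I$ be a ring without unit and $A=\Z\ltimes I$. The congruence groups $GL_k(I)=\ker(GL_k(A)\to GL_k(\Z))$ form a functor $GL(I)$ on the category $\bS(\Z)$ of finitely generated free abelian groups and monomorphisms with a chosen splitting. Put
\[
\TT_i=\Tor_i^A(\Z,\Z)\qquad(i\geq1),
\]
and let $e\leq\infty$ be the least $i$ with $\TT_i\neq0$. Suslin \cite{Su} showed that $e$ is the first degree in which the homology of $GL(I)$ is not stably constant. Djament \cite{Dj} extended this as follows. Throughout, \emph{degree} means weak polynomial degree in the sense of \cite{DV19}.

\begin{thi}[Djament]\label{tD}
The functor $H_n(GL(I);\Z)$ has degree at most $2\lfloor n/e\rfloor$. For $n=me$ it agrees, modulo functors of degree at most $2m-2$, with $(\gl(\TT_e)^{\otimes m})_{\Sym_m}$, the action being twisted by the sign if $e$ is odd.
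\end{thi}

This describes one layer of the functor, and only when $e$ divides $n$. To describe them all we need some notation. Let $\E$ be the category of pairs $(U,W)$ of finitely generated free abelian groups. Let $\D$ be the category of such pairs with a pairing $W\otimes U\to\Z$, possibly degenerate, and let $\pi:\D\to\E$ forget the pairing. The category $\bS(\Z)$ sits in $\D$ through $V\mapsto(V,V^*)$, and $GL(I)$ extends to a functor $\Gamma$ on $\D$ (\S\ref{s21}). Write $\pi_!$ for derived left Kan extension.

Let $F$ be the homotopy fibre of $BGL(A)^+\to BGL(\Z)^+$. Consider the spectrum and the spaces
\begin{gather*}
\bE(U,W)=\bigvee_{i\geq1}\Sigma^iH(U\otimes\TT_i\otimes W),\\
Z(U,W)=\Omega^\infty\bE(U,W)=\prod_{i\geq1}K(U\otimes\TT_i\otimes W,i),\qquad \ZZ=Z(\Z,\Z).
\end{gather*}
For a non-zero commutative ring $\kk$, put $S_m=(H\kk\wedge\bE^{\wedge m})_{h\Sym_m}$. This is a complex of functors of degree at most $2m$, which depends only on the groups $\TT_i$. Let $S_m^\circ$ be its \emph{traceless part}: the fibre of the universal map from $\pi^*S_m$ to a complex of lower degree (\S\ref{s14}).

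\begin{thi}\label{tA}
Let $I$ be any ring without unit and $X=C_*(B\Gamma;\kk)$.
\begin{enumerate}
\item There is an equivalence $\pi_!X\simeq C_*(F\times Z;\kk)$ of complexes of functors on $\E$.
\item There is a tower $X\to\dots\to X_1\to X_0\to X_{-1}=0$ in which, stably, the fibre of $X\to X_m$ is $(m+1)e$-connective and
\[
\fib(X_m\to X_{m-1})\simeq C_*(F;\kk)\otimes_\kk S_m^\circ .
\]
Hence, modulo stably zero functors, there is a spectral sequence
\[
E^1_{m,n}=H_n\big(C_*(F;\kk)\otimes_\kk S_m^\circ\big)\Longrightarrow H_n(GL(I);\kk),
\]
with $E^1_{m,n}=0$ for $n<me$.
\end{enumerate}
\end{thi}

The first consequence is the optimal form of Theorem~\ref{tD}, valid for every $n$. Let $\mu(n)$ be the largest $m\geq0$ such that the reduced $\kk$-homology of $\ZZ^{\wedge m}$ is non-zero in some degree $\leq n$. Clearly $\mu(n)\leq\lfloor n/e\rfloor$.

\begin{thi}\label{tB}
For all $I$, $\kk$ and $n$:
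\begin{enumerate}
\item $\max_{j\leq n}\deg H_j(GL(I);\kk)=2\mu(n)$;
\item $H_n(GL(I);\kk)$ is isomorphic to $V\mapsto H_n(F\times Z(V,V^*);\kk)$ modulo functors of degree at most $2\mu(n)-2$;
\item $H_n(GL(I);\kk)$ has degree $2\mu(n)$ if the reduced $\kk$-homology of $F_+\wedge\ZZ^{\wedge\mu(n)}$ is non-zero in degree $n$, and degree at most $2\mu(n)-2$ otherwise.
\end{enumerate}
\end{thi}

Rationally the spectral sequence degenerates. Let $T^{[m]}(V)$ be the kernel of all the contractions on $\Q\otimes V^{\otimes m}\otimes V^{*\otimes m}$, and let $\TT_\Q$ be the graded vector space $\bigoplus_{i\geq1}\TT_i\otimes\Q$.

\begin{thi}\label{tC}
Modulo stably zero functors, $H_n(GL(I);\Q)$ has a finite filtration whose quotients are
\[
\Big(T^{[m]}\otimes\big(H_*(F;\Q)\otimes\TT_\Q^{\otimes m}\big)_n\Big)_{\Sym_m}\qquad(m\geq0),
\]
where $\Sym_m$ acts diagonally, with Koszul signs. Its degree is exactly twice the largest $m$ such that $(H_*(F;\Q)\otimes\TT_\Q^{\otimes m})_n\neq0$.
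\end{thi}

Here $H_*(F;\Q)$ is the free graded commutative algebra on the relative groups $K_i(A,I)\otimes\Q$, $i\geq1$.

In characteristic $p$ we obtain a closed formula for the classical congruence groups, by a separate argument. Let $\OO$ be the ring of integers of a number field and $SL_k(\OO,p^s)$ the principal congruence subgroup of level $p^s$. Put
\[
\Lambda=\Lambda^*_{\Fp}\big(\fsl_k(\OO/p)^\vee\big),\qquad \wH^*=\colim_s H^*(SL_k(\OO,p^s);\Fp).
\]
In each degree and for large $k$, the completed cohomology $\wH^*$ is a trivial representation independent of $k$ \cite{CE}. Calegari \cite{Cal} identified it with the cohomology of a fibre of $K$-theory spaces. Let $\ell=p$ if $p\geq5$, and $\ell=p^2$ if $p\leq3$.

\begin{thi}\label{tE}
Fix $\OO$, $p$ and $d$. For all large $k$ and all $p^s\geq\ell$, the following hold in degrees $\leq d$.
\begin{enumerate}
\item $H^*(SL_k(\OO,p^s);\Fp)$ is a free $\Lambda$-module with space of generators $\wH^*$. It has an $SL_k(\OO/p^s)$-stable filtration with associated graded algebra $\Lambda\otimes\wH^*$.
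\item If $p^s>\ell$, there is a canonical isomorphism of algebras and of representations
\[
H^*(SL_k(\OO,p^s);\Fp)\cong\Lambda\otimes\wH^*.
\]
\end{enumerate}
\end{thi}

The second assertion can fail for $p^s=\ell$ (Remark~\ref{rBMS}).

The proof of Theorem~\ref{tA} rests on two observations. First, $\pi_!$ changes a polynomial functor only by terms whose degree is smaller by at least two. Second, adding a pair with zero pairing replaces $\Gamma$ by its semidirect product with a Heisenberg group, and the colimit of these Heisenberg groups can be computed.

\paragraph*{Relation to earlier results}
From \cite{Dj} we use the fact that the homology of congruence groups is weakly polynomial. We also use Scorichenko's theorem \cite{Sco,Dj12}. The use of degenerate pairings comes from \cite{DV10,Dj12,Dj}. Proposition~\ref{ptri} is a derived version of the comparison theorems of \cite{DV19} and \cite{Dj}. Theorem~\ref{tC} is a group-theoretic counterpart of Hanlon's decomposition \cite{Ha} of the stable cohomology of matrix Lie algebras. The papers \cite{CMNR,GL,Ba} bound degrees and stable ranges under stable rank hypotheses, but do not identify the functors.

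For $I=p^s\Z$, Theorem~\ref{tD} gives the top exterior power in Theorem~\ref{tE}. Calegari \cite{Cal} computed the mod $p$ cohomology in degree $2$ and proposed the general formula. Randal-Williams \cite{RW} proved it for $\OO=\Z$ and odd $p$ in degrees $<p-1$, and asked what happens in higher degrees and for other number rings. We follow these authors in using the completed cohomology spectral sequence, in testing invariant classes by a differential $d_2$, and in using the cohomology of tensor powers. The restriction on the degree is removed by two further steps: restriction to a cyclic subgroup, and extension of scalars from the exterior algebra to the shuffle algebra.

Some questions remain. We do not compute the differentials in Theorem~\ref{tA} for general $\kk$, we give no explicit stable ranges, and we do not treat the hermitian groups of \cite{Dj}. Theorem~\ref{tE} omits the levels $2$ and $3$. For $\OO=\Z$ and level $\ell$, we do not know whether its filtration splits beyond the range of \cite{RW}.

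\paragraph*{Organisation of the article}
Section~\ref{s1} studies $\pi_!$ on polynomial functors. Section~\ref{s2} applies this to congruence groups and proves Theorems~\ref{tA}--\ref{tC}. Section~\ref{s3}, which is independent of the first two, proves Theorem~\ref{tE}.

\subsubsection*{General conventions and notation}
Complexes of functors to $\kk$-modules are viewed in the derived $\infty$-category, and their tensor products are derived. A complex is \emph{$n$-connective} if its homology vanishes below degree $n$. Homotopy colimits preserve connectivity. We often use the fact that a right adjoint functor is homotopy cofinal.

\section{Formal framework: modules with a pairing}\label{s1}

We compare polynomial functors of modules with a pairing to polynomial functors of the underlying modules. We then recall how such functors compute the stable homology of linear groups, and construct their Taylor towers.

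\subsection{Pairings and polynomial functors}

Let $R$ be a ring. Let $\E(R)$ be the additive category of pairs $(P,Q)$, with $P$ a right and $Q$ a left finitely generated projective module. Let $\D(R)$ be the category of triples $(P,Q,\beta)$, where $\beta:Q\times P\to R$ is bilinear. Its morphisms are the maps of $\E(R)$ that preserve the pairings. It is symmetric monoidal under orthogonal sum $\oplus$, and $0$ is initial.

The perfect pairings form the category $\bS(R)$. We write $R^k$ for the standard one, whose automorphism group is $GL_k(R)$. Every object maps to some $R^k$, because $(P,Q,\beta)$ maps to the perfect pairing $(Q^*,Q)$. In this section we omit $R$ when no confusion can arise.

For a complex $Y$ on $\D$, put $\tau_tY(x)=Y(t\oplus x)$, and let $\Delta_tY$ be the cone of $Y\to\tau_tY$. A functor $T$ is \emph{stably zero} if every element of every $T(x)$ dies in some $T(t\oplus x)$. The word \emph{stably} always means modulo such functors. By \cite{DV19}, they form a localising subcategory, and $\delta_t=\operatorname{coker}(\mathrm{id}\to\tau_t)$ is exact on the quotient.

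A functor has \emph{degree $\leq d$} if all its $(d+1)$-fold differences $\delta_{t_0}\cdots\delta_{t_d}$ are stably zero. Negative degree means stably zero. The functors of degree $\leq d$ also form a localising subcategory. A complex has degree $\leq d$ if all its homology functors do, that is, if all the $\Delta_{t_0}\cdots\Delta_{t_d}Y$ are stably acyclic.

Here the $t_i$ range over \emph{all} objects of $\D$. This is stronger than the condition used for degenerate forms in \cite{Dj}, so we prove the comparison statements that we need. On $\E$ the same definitions give the usual degree of Eilenberg and Mac Lane.

\subsection{Forgetting the pairing}

For $Y$ on $\D$, define
\[
\Theta Y(x)=\hocolim_{y\in\D}Y(x\oplus y).
\]
Let $\bar\Theta Y$ be the cone of the map $Y\to\Theta Y$ given by $y=0$.

\begin{lm}\label{lkan}
The map $Y\to\Theta Y$ is the unit $Y\to\pi^*\pi_!Y$. The functor $\pi_!$ commutes with translations and differences, and it kills stably acyclic complexes.
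\end{lm}

\begin{proof}
The value $\pi_!Y(\pi x)$ is the homotopy colimit of $Y(y)$ over the pairs $(y,f:\pi y\to\pi x)$. The functor $y\mapsto(x\oplus y,\mathrm{pr})$ from $\D$ to this category has the left adjoint
\[
(y,f)\mapsto(\pi y,\ \beta_y-f^*\beta_x),
\]
so it is cofinal. Thus the natural map $\Theta Y\to\pi^*\pi_!Y$ is an equivalence. Since $\Theta$ commutes with $\tau_t$ and $\pi$ is essentially surjective, $\pi_!\tau_t\simeq\tau_{\pi t}\pi_!$, and likewise for $\Delta_t$.

For the last claim, truncation reduces us to a stably zero functor $T$. It is the filtered union of the kernels of the maps $T\to\tau_tT$, so we may assume that one of these maps is zero. The composite
\[
H_*(\D;T)\to H_*(\D;\tau_tT)\to H_*(\D;T)
\]
is the identity, because there is a natural transformation $\mathrm{id}\to t\oplus-$. Hence $H_*(\D;T)=0$. The same applies to each $\tau_xT$, so $\Theta T\simeq0$.
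\end{proof}

\begin{pr}\label{ptri}
If $Y$ has degree $\leq d$, then $\pi_!Y$ has degree $\leq d$ and $\bar\Theta Y$ has degree $\leq d-2$.
\end{pr}

\begin{proof}
The first claim follows from Lemma~\ref{lkan}. As $\bar\Theta$ commutes with differences, it remains to show that $\bar\Theta Y$ is stably acyclic when $Y$ has degree $\leq1$.

Work in the quotient of the derived category by the stably acyclic complexes. The quotient functor preserves colimits, and $\D$ is contractible. So $\bar\Theta Y\simeq\hocolim_yL(y)$, where $L(y)=\Delta_yY$. The map $L(y)\oplus L(y')\to L(y\oplus y')$ has cone $\Delta_y\Delta_{y'}Y$, so it is an equivalence.

Apply the formula of Lemma~\ref{lkan} to the functor $L$. We get $\pi^*\pi_!L(x)\simeq L(x)\oplus\hocolim L$. Therefore $L\simeq\pi^*L'$, where $L'$ is the cone of $\pi_!L(0)\to\pi_!L$. It follows that the natural map
\[
L(P,0,0)\oplus L(0,Q,0)\to L(P,Q,\beta)
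\]
does not depend on $\beta$. It is an equivalence for $\beta=0$, hence always.

The functor $(P,Q,\beta)\mapsto P$ is right adjoint to $P\mapsto(P,0,0)$. So the colimit of the first summand can be taken over the category of projective modules. That category has the final object $0$, and $L(0)=0$, so the colimit vanishes. The same holds for the second summand.
\end{proof}

\begin{cor}\label{ctri}
\begin{enumerate}
\item Suppose that $H_jY$ has degree $\leq d$ for all $j\leq n$. Then $H_n\Theta Y$ has degree $\leq d$, and the kernel and cokernel of $H_nY\to H_n\Theta Y$ have degree $\leq d-2$.
\item If the $H_jY$ with $j<n$ have bounded degree and $\pi_!Y$ is $n$-connective, then $Y$ is stably $n$-connective. In particular, a complex of finite degree killed by $\pi_!$ is stably acyclic.
\item A functor of finite degree on $\D$ has the same degree as its restriction to $\bS$.
\end{enumerate}
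\end{cor}

\begin{proof}
For (1), replacing $Y$ by its truncation to degrees $\leq n$ changes neither $H_nY$ nor $H_n\Theta Y$. Now apply Proposition~\ref{ptri}.

For (2), if $d$ bounds the degrees of the $H_jY$ with $j<n$, then so does $d-2$ by (1). Iterate.

For (3), restriction preserves stably zero functors, because every object maps to some $R^k$. So it does not increase degrees. By (1) we may then assume that the functor is of the form $\pi^*M$. Both degrees now equal that of $M$, since every object of $\E$ is a retract of some $\pi(R^k)$.
\end{proof}

We shall need one explicit colimit.

\begin{pr}\label{pcoend}
Let $M$ and $N$ be degreewise free simplicial right and left $R$-modules. The pairings induce a weak equivalence
\[
\hocolim_{(P,Q,\beta)\in\D}\ (M\otimes_RQ)\times(P\otimes_RN)\longrightarrow M\otimes_RN .
\]
\end{pr}

\begin{proof}
Arguing degreewise and passing to filtered colimits, we may take $M$ and $N$ discrete and finitely generated. The source is then the nerve of the category of objects $y$ of $\D$ with a map $(N^*,M^*)\to\pi y$. Pulling back the pairing of $y$ gives a pairing $b$ on $(N^*,M^*)$, that is, an element of $M\otimes_RN$. The category is the disjoint union of the subcategories on which $b$ is constant. Each of them has the initial object $(N^*,M^*,b)$.
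\end{proof}

\subsection{Stable homology of linear groups}

Let $\G(R)$ be the Grothendieck construction of the sequence $k\mapsto GL_k(R)$. Its nerve is $BGL(R)$, and $k\mapsto R^k$ defines a functor $\G(R)\to\D(R)$. The graph of this functor induces a map
\begin{equation}\label{esco}
\hocolim_{\G(R)}Y\longrightarrow C_*(BGL(R))\otimes\hocolim_{\D(R)}Y .
\end{equation}
Its source computes $\colim_kH_*(GL_k(R);Y(R^k))$. Scorichenko's theorem \cite{Sco} says that, for every ring $R$, the map \eqref{esco} is an equivalence when $Y=\pi^*M$ and $M$ is a polynomial functor on $\E(R)$. See \cite[\S\S1 and 5]{Dj12} for a published proof.

\begin{pr}\label{psco}
Let $Y$ be a functor from $\D(R)$ to spaces, each of whose integral homology functors has finite degree. Then
\[
\hocolim_{\G(R)}Y\to BGL(R)\times\hocolim_{\D(R)}Y
\]
is a homology equivalence.
\end{pr}

\begin{proof}
Both sides of \eqref{esco} preserve colimits and connectivity. So it suffices to treat a complex $Y$ of degree $\leq d$, and Scorichenko's theorem extends to the complexes $\pi^*M$ with $M$ of finite degree. If $d<0$, both sides vanish, by Lemma~\ref{lkan}. In general, use the triangle $Y\to\pi^*\pi_!Y\to\bar\Theta Y$, Proposition~\ref{ptri} and induction on $d$.
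\end{proof}

\subsection{Taylor towers}\label{s14}

On $\D$ or on $\E$, let $\C_d$ consist of the complexes whose differences $\Delta_{t_0}\cdots\Delta_{t_d}$ are all acyclic, and not merely stably acyclic. It is the common kernel of a set of functors that preserve limits and colimits. Hence it is reflective, and the reflection $P_d$ preserves colimits. Put $P_{-1}=0$ and $\gr_d=\fib(P_d\to P_{d-1})$. For $N$ in $\C_d(\E)$ with $P_{d-1}N=0$, the \emph{traceless part} of $N$ is
\[
N^\circ=\fib(\pi^*N\to P_{d-1}\pi^*N).
\]

On $\E$, the category $\C_d$ consists of the complexes of degree $\leq d$. It is closed under truncations, so $P_d$ preserves connectivity there. Pirashvili's lemma \cite{Pi}, which follows from the sum--diagonal adjunction, says that $P_{d-1}$ kills the diagonal of any functor on $\E^d$ that vanishes whenever one argument is zero.

\begin{pr}\label{ptower}
\begin{enumerate}
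\item $\pi_!P_d\simeq P_d\pi_!$.
\item If $Y$ has degree $\leq d$, then $Y\to P_dY$ is a stable equivalence.
\item For every $Y$, the complex $\gr_dY$ is stably equivalent to $(\gr_d\pi_!Y)^\circ$.
\end{enumerate}
\end{pr}

\begin{proof}
Both $\pi^*$ and $\pi_!$ preserve $\C_d$, so (1) follows by adjunction.

In (2), $\pi_!Y$ lies in $\C_d$. So $\pi_!$ kills the cone of $Y\to P_dY$, and Corollary~\ref{ctri}(2) applies.

For (3), put $N=\gr_d\pi_!Y\simeq\pi_!\gr_dY$. The cone of the unit $\gr_dY\to\pi^*N$ has degree $\leq d-2$. Apply the exact functor $\fib(\mathrm{id}\to P_{d-1})$. It fixes $\gr_dY$ and sends $\pi^*N$ to $N^\circ$. By (2), it sends the cone to a stably acyclic complex.
\end{proof}

\section{The case of congruence groups}\label{s2}

From now on $\D=\D(\Z)$ and $\E=\E(\Z)$. We extend $GL(I)$ to $\D$, compute its Kan extension to $\E$, and read off the layers.

\subsection{Congruence groups of degenerate pairings}\label{s21}

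For $x=(U,W,\beta)$, give $J(x)=U\otimes I\otimes W$ the product
\[
(u\otimes a\otimes w)(u'\otimes a'\otimes w')=\beta(w,u')\,u\otimes aa'\otimes w'.
\]
Let $\Gamma(x)$ be the group of units of $\Z\ltimes J(x)$ that lie in $1+J(x)$. This defines a functor on $\D$ whose restriction to $\bS(\Z)$ is $GL(I)$.

We use the following result of Djament \cite[\S2.5]{Dj}. For every ring $R$ and every two-sided ideal $J$, the functor
\[
V\mapsto H_n\big(\ker(\mathrm{Aut}(V)\to\mathrm{Aut}(V/VJ));\kk\big)
\]
on $\bS(R)$ has degree at most $2n$.

\begin{lm}\label{lpol}
The functor $H_n(\Gamma;\kk)$ on $\D$ has degree at most $2n$.
\end{lm}

\begin{proof}
Let $x_0,\dots,x_r$ be objects of $\D$, with $r=2n+1$, and let $x$ be their sum. The decomposition of $x$ makes $J=J(x)$ a bimodule over the product ring $\Z^{r+1}$. Form $R=\Z^{r+1}\ltimes J$, with idempotents $\varepsilon_0,\dots,\varepsilon_r$. The congruence group of $\bigoplus_a(\varepsilon_aR)^{k_a}$ relative to $J$ is $\Gamma(\bigoplus_ax_a^{\oplus k_a})$, compatibly with inclusions of summands.

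By the quoted result, every element of $\delta_{\varepsilon_1R}\cdots\delta_{\varepsilon_rR}H_n$ at $\varepsilon_0R$ dies after adding some free module $R^k$. This says that every element of $\delta_{x_1}\cdots\delta_{x_r}H_n(\Gamma;\kk)(x_0)$ dies after adding some $x^{\oplus k}$.
\end{proof}

The group $\Gamma(y)$ acts on the object $y_A$ of $\D(A)$ obtained by extension of scalars. An element $g$ acts by left multiplication on $U_y\otimes A$, and by right multiplication with $g^{-1}$ on $A\otimes W_y$. These actions are natural in $y$. So, if $\K$ is the Grothendieck construction of $\Gamma$ over $\D$, we get a functor $\K\to\D(A)$.

Since $GL_k(A)=GL_k(I)\rtimes GL_k(\Z)$, the Grothendieck construction of $\Gamma$ over $\G(\Z)$ is $\G(A)$. The composite $\G(A)\to\K\to\D(A)$ is the standard functor.

\begin{lm}\label{lF}
The map $BGL(A)\to BGL(\Z)\times B\K$ is a homology equivalence, and $B\K\simeq F$.
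\end{lm}

\begin{proof}
The first claim is Proposition~\ref{psco} for $B\Gamma$. Orthogonal sum makes $B\K$ an $H$-space. It is connected, because $0$ maps to every object. We therefore get a homology equivalence of simple spaces $BGL(A)^+\to BGL(\Z)^+\times B\K$ over $BGL(\Z)^+$. It is a weak equivalence, and we take fibres.
\end{proof}

\subsection{Heisenberg groups}

Fix $(U,W)$ in $\E$ and let $x_0=(U,W,0)$. Everything in this subsection is natural in $(U,W)$. Put $M=U\otimes I$ and $N=I\otimes W$, a right and a left $A$-module. For $z=(P,Q,\beta)$ in $\D(A)$, the pairing $\beta$ and the product of $I$ give a bilinear map
\[
\langle\ ,\ \rangle:(M\otimes_AQ)\times(P\otimes_AN)\to U\otimes I\otimes W .
\]
Let $\He(z)$ be the set $(M\otimes_AQ)\times(P\otimes_AN)\times(U\otimes I\otimes W)$ with the group law
\[
(m,n,c)(m',n',c')=(m+m',\,n+n',\,c+c'+\langle m,n'\rangle).
\]
Write $J(x_0\oplus y)$ in $2\times2$ blocks. As the pairing of $x_0$ is zero, the projection to $J(y)$ is a split ring homomorphism whose kernel has cube zero. This gives a natural isomorphism
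\begin{equation}\label{ehe}
\Gamma(x_0\oplus y)\cong\He(y_A)\rtimes\Gamma(y),
\end{equation}
in which $\Gamma(y)$ acts through its action on $y_A$.

\begin{pr}\label{phe}
There is a natural weak equivalence $\hocolim_{\D(A)}B\He\simeq Z(U,W)$.
\end{pr}

\begin{proof}
The group $\He(z)$ is the central extension defined by the cocycle $\langle m,n'\rangle$. So $B\He(z)$ is, naturally in $z$, the homotopy fibre of the cup product map
\[
K(M\otimes_AQ,1)\times K(P\otimes_AN,1)\to K(U\otimes I\otimes W,2).
\]
The target does not depend on $z$. Hence the homotopy colimit of the fibres is the fibre of the map from the homotopy colimit of the sources.

Choose free simplicial resolutions of $I$ as a right and as a left $A$-module. Tensor them with $U$ and $W$ respectively, and suspend each once. Since $P$ and $Q$ are projective, Proposition~\ref{pcoend} applied to these simplicial modules computes the colimit of the sources. It identifies the map, up to sign, with the one induced by multiplication
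\[
U\otimes(I\otimes^{\mathbf L}_AI)[2]\otimes W\to U\otimes I[2]\otimes W .
\]
The cone of $I\otimes_A^{\mathbf L}I\to I$ is $I\otimes_A^{\mathbf L}\Z$. So the fibre is the space associated with the complex $U\otimes(I\otimes^{\mathbf L}_A\Z)[1]\otimes W$. Finally, $(I\otimes^{\mathbf L}_A\Z)[1]$ has homology $\TT_i$ in degree $i\geq1$ and none elsewhere. Like every complex of abelian groups, it is equivalent to its homology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tA}(1)]
By Lemma~\ref{lkan} and \eqref{ehe}, $\pi_!X(U,W)$ is the chain complex of the space
\[
Y=\hocolim_{y\in\D}B\Gamma(x_0\oplus y)\simeq\hocolim_{\K}B\He .
\]
The functor $\K\to\D(A)$, Lemma~\ref{lF} and Proposition~\ref{phe} give a natural map
\[
f:Y\to B\K\times\hocolim_{\D(A)}B\He\simeq F\times Z(U,W).
\]
It fits in the commutative square
\[
\begin{array}{ccc}
\hocolim_{\G(A)}B\He&\longrightarrow&BGL(\Z)\times Y\\[2pt]
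\big\downarrow&&\big\downarrow{\scriptstyle 1\times f}\\[2pt]
BGL(A)\times Z(U,W)&\longrightarrow&BGL(\Z)\times F\times Z(U,W).
\end{array}
\]
The top arrow is a homology equivalence by Proposition~\ref{psco} over $\Z$, applied to $B\Gamma(x_0\oplus-)$; Lemma~\ref{lpol} gives the hypothesis. The left arrow is one by the same proposition over $A$. Indeed, the homology functors of $\He$ have finite degree, by the spectral sequence of the central extension. The bottom arrow is one by Lemma~\ref{lF}. Hence $1\times f$ is a homology equivalence, and so is its retract $f$.
\end{proof}

\subsection{Layers and degree}

\begin{proof}[Proof of Theorem~\ref{tA}(2)]
If $e=\infty$, then $\bE$ is trivial, and what follows applies with every ``$(m+1)e$-connective'' read as ``acyclic''.

The Goodwillie tower of $\Sigma^\infty_+\Omega^\infty\bE$ is natural in $\bE$ and has layers $(\bE^{\wedge m})_{h\Sym_m}$. As $\bE$ is $e$-connective with $e\geq1$, the fibre of the map to the $m$-th stage is $(m+1)e$-connective \cite{Go}. By the first part of the theorem, we get a tower $\pi_!X\to G_m$ with layers $C_*(F;\kk)\otimes S_m$. The fibre $R_m$ of $\pi_!X\to G_m$ is $(m+1)e$-connective.

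The complex $H\kk\wedge\bE^{\wedge m}$ is the diagonal of a functor of $2m$ variables that is additive in each of them. So $S_m$ lies in $\C_{2m}$, and $P_{2m-1}S_m=0$ by Pirashvili's lemma. For $d\leq2m+1$ and $m'>m$, it follows that $P_dR_m\simeq P_dR_{m'}$. This complex is arbitrarily highly connective, hence zero. Therefore $P_{2m}\pi_!X\simeq P_{2m+1}\pi_!X\simeq G_m$, and
\[
\gr_{2m}\pi_!X\simeq C_*(F;\kk)\otimes S_m,\qquad \gr_{2m+1}\pi_!X\simeq0 .
\]

Put $X_m=P_{2m}X$. Proposition~\ref{ptower}(3) identifies the layers, since the $P_d$ commute with tensoring by $C_*(F;\kk)$. The fibre of $X\to X_m$ is sent by $\pi_!$ to $R_m$. By Lemma~\ref{lpol}, its homology below any given degree has bounded polynomial degree. So it is stably $(m+1)e$-connective, by Corollary~\ref{ctri}(2). The $m$-th layer is stably $me$-connective for the same reason.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tB}]
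By Corollary~\ref{ctri}(3), we may compute degrees on $\D$. Write $H_n(F\times Z(U,W);\kk)=\Phi_n(U\otimes W)$, where $\Phi_n(\Z^k)=H_n(F\times\ZZ^k;\kk)$. The $m$-th cross-effect of $\Phi_n$ at $(\Z,\dots,\Z)$ is the $n$-th reduced $\kk$-homology group of $F_+\wedge\ZZ^{\wedge m}$. The degree $m_n$ of $\Phi_n$ is the largest $m$ for which this group is non-zero.

The functor $\Phi_n(U\otimes W)$ on $\E$ has degree at most $2m_n$. Take its cross-effect at $m_n$ copies of $(\Z,0)$ and $m_n$ copies of $(0,\Z)$. This contains the top cross-effect of $\Phi_n$ as a summand, so the degree is exactly $2m_n$. Moreover, $F_+\wedge\ZZ^{\wedge m}$ and $\ZZ^{\wedge m}$ have the same connectivity in $\kk$-homology. Hence $\max_{j\leq n}m_j=\mu(n)$.

Let $d=\max_{j\leq n}\deg H_j(\Gamma;\kk)$. It is finite, and it is non-negative because of $H_0$. By Corollary~\ref{ctri}(1) and Theorem~\ref{tA}(1), the functors $H_j(\Gamma;\kk)$ and $H_j(F\times Z;\kk)$ agree modulo degree $d-2$ for all $j\leq n$. Thus $d=2\mu(n)$, and the three assertions follow.
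\end{proof}

\begin{ex}
Take $I=\Z[1/p]/\Z$ with zero product, so that $GL_k(I)=I^{k^2}$.

Here $e=1$, but $H_2(GL(I);\Z)=0$. In \cite{Dj}, Theorem~\ref{tD} comes with the further assertion that the degree is exactly $2m$ for $n=me$. By Theorem~\ref{tB}, that holds if and only if $\TT_e^{\otimes m}\neq0$.

With coefficients in $\Fp$, the first non-constant homology is in degree $2$, and all odd homology vanishes. So the bound of \cite{Dj} need not be reached between multiples of the first non-excisive degree, a question left open in \cite[\S2.5]{Dj}. Also $\TT_3\cong I$, so $Z$ has non-zero $\Fp$-homology in some odd degrees. Thus an individual $H_n(GL(I);\Fp)$ can have smaller degree than $H_n(F\times Z;\Fp)$.
\end{ex}

\subsection{Rational coefficients}

Take $\kk=\Q$ and put $T^{a,b}(U,W)=\Q\otimes U^{\otimes a}\otimes W^{\otimes b}$, viewed on $\E$ or on $\D$. It is classical that polynomial functors from $\E$ to $\Q$-vector spaces are direct sums of summands of the $T^{a,b}$. There are no non-zero maps between the $T^{a,b}$ for different $(a,b)$.

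\begin{lm}\label{lrat}
On rational functors of finite degree, $\pi_!$ is concentrated in degree $0$, hence exact. Moreover $(T^{m,m})^\circ$ is stably equivalent to the kernel $T^{[m]}$ of the contractions $c_{ij}:T^{m,m}\to T^{m-1,m-1}$.
\end{lm}

\begin{proof}
Apply Proposition~\ref{pcoend} to $K(\Z^b,2)$ and $K(\Z^a,2)$. In rational homology, take the part that is linear in each of the $a+b$ basis vectors. We find that $H_*(\D;T^{a,b})$ vanishes unless $a=b$, in which case it has dimension $a!$ and lies in degree $0$. A basis is then given by the tensors
\[
e_1\otimes\dots\otimes e_a\otimes e^*_{\sigma(1)}\otimes\dots\otimes e^*_{\sigma(a)}\qquad(\sigma\in\Sym_a),
\]
since they are dual to the complete contractions. Expanding $T^{a,b}(x_0\oplus y)$ gives
\[
\pi_!T^{a,b}\simeq\bigoplus_\nu T^{a-|\nu|,\,b-|\nu|}.
\]
Here $\nu$ runs over the partial matchings between the factors $U$ and the factors $W$.

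Call a functor \emph{good} if its image under $\pi_!$ is concentrated in degree $0$. We have shown that $\pi^*M$ is good for every polynomial $M$. Let $T$ have degree $\leq d$. The kernel and cokernel of $T\to\pi^*H_0\pi_!T$ have degree $\leq d-2$, so they are good by induction. The long exact sequences show that the image is good, and then that $T$ is.

The map $\pi_!c_{ij}$ sends the summand $\nu$ isomorphically to the summand $\nu\setminus\{(i,j)\}$ if $(i,j)\in\nu$, and kills it otherwise. By exactness, $\pi_!T^{[m]}$ is the summand $\nu=\emptyset$, that is, $T^{m,m}$. So $\pi_!P_{2m-1}T^{[m]}=0$, and $P_{2m-1}T^{[m]}$ is stably acyclic. On the other hand, $T^{m,m}/T^{[m]}$ has degree $\leq2m-2$. Proposition~\ref{ptower}(2) now gives $(T^{m,m})^\circ\simeq T^{[m]}$ stably.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tC}]
We have $S_m=(T^{m,m}\otimes\TT_\Q^{\otimes m})_{\Sym_m}$. By Lemma~\ref{lrat}, the terms $E^1_{m,n}$ of Theorem~\ref{tA} are the stated quotients. The exact functor $\pi_!$ sends $E^1_{m,n}$ to a sum of summands of $T^{m,m}$. So it kills every differential, and Corollary~\ref{ctri}(2) shows that the differentials are stably zero.

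Finally, $T^{m,m}(\Z^m,\Z^m)$ contains the regular representation of $\Sym_m$. So $\pi_!E^1_{m,n}\neq0$ whenever $(H_*(F;\Q)\otimes\TT_\Q^{\otimes m})_n\neq0$, and $E^1_{m,n}$ then has degree exactly $2m$.
\end{proof}

\section{The case of number rings}\label{s3}

We prove Theorem~\ref{tE} by showing that the completed cohomology spectral sequence degenerates. In this section cohomology has coefficients in $\Fp$ unless others are shown, and $k$ is large with respect to a fixed $d$.

\subsection{Completed cohomology}

Let $\hG=SL_k(\OO\otimes\Z_p)$, with congruence subgroups $\hG(p^s)$, and put $L=\fsl_k(\OO/p)$. For $p^s\geq\ell$, the group $\hG(p^s)$ is uniform, with Frattini quotient $\hG(p^s)/\hG(p^{s+1})\cong L$. Its continuous cohomology is therefore $\Lambda$ \cite{La,SW}.

The complex of smooth $\hG$-modules
\[
\wC=\colim_sC^*\big(SL_k(\OO);\mathrm{Map}(SL_k(\OO/p^s),\Fp)\big)
\]
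has cohomology $\wH^*$, and $H^*(\hG(p^s);\wC)=H^*(SL_k(\OO,p^s))$. In degrees $\leq d$, the groups $\wH^*$ are independent of $k$ and $\hG$ acts trivially on them. This is the theorem of \cite{CE}, stated for number fields in \cite[Theorem 0.1]{Cal}. It is given there with $\Z_p$-coefficients; the mod $p$ form follows by universal coefficients, because $\hG$ is perfect. In rows $t\leq d$ we thus have a multiplicative equivariant spectral sequence
\begin{equation}\label{ess}
E_2^{r,t}=\Lambda^r\otimes\wH^t\Longrightarrow H^{r+t}(SL_k(\OO,p^s)).
\end{equation}

\subsection{Invariant forms}

Assume that $p\nmid k$, so that $\gl_k=\fsl_k\oplus\{\text{scalars}\}$. Put $G=SL_k(\OO/\ell)$ and $G'=SL_k(\Z/\ell)\subset G$. Let $\Sh^j=(L^\vee)^{\otimes j}$ be the space of $j$-linear forms on $L$, over $\Fp$. With the signed shuffle product, $\Sh$ is an algebra that contains $\Lambda$ as the subalgebra of alternating forms.

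For $\sigma\in\Sym_j$, define a form on $\gl_k(\Fp)$ by
\[
\tr_\sigma(X_1,\dots,X_j)=\sum_{n_1,\dots,n_j}\prod_i(X_i)_{n_i,n_{\sigma(i)}} .
\]
It is a product of traces, one for each cycle of $\sigma$. We use the following computation of $H^*(SL_k(\Fp);(\gl_k(\Fp)^\vee)^{\otimes j})$ for $k$ large with respect to $j$.
\begin{itemize}
\item In degree $0$, the $\tr_\sigma$ form a basis.
\item In degree $1$, it vanishes.
\item In degree $2$, a basis is obtained by inserting, after one of the $j$ matrices in a $\tr_\sigma$, the class $\epsilon$ of the extension $SL_k(\Z/p^2)\to SL_k(\Fp)$.
\end{itemize}
This is due to \cite{FFSS} and \cite{Be}. See \cite[\S2.2]{RW} for this form of it, and \cite[\S1.3]{RW} for the passage from $GL$ to $SL$.

\begin{lm}\label{lH1}
$H^1(G';\Sh^j)=0$ for $0\leq j\leq d$.
\end{lm}

\begin{proof}
As a $G'$-module, $\Sh^j$ is a summand of a sum of copies of $(\gl_k(\Fp)^\vee)^{\otimes j}$. This settles the case $\ell=p$.

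For $\ell=p^2$, use the five-term sequence of $SL_k(\Z/p^2)\to SL_k(\Fp)$. It identifies $H^1(G';(\gl_k(\Fp)^\vee)^{\otimes j})$ with the kernel of the transgression on the invariant forms on $\fsl_k(\Fp)\times\gl_k(\Fp)^j$. These forms are spanned by the $\tr_\sigma$ with $\sigma\in\Sym_{j+1}$ and $\sigma(1)\neq1$. The transgression substitutes $\epsilon$ for the first argument. So it sends these $\tr_\sigma$, up to sign, to distinct basis elements, and it is injective.
\end{proof}

Let $\partial:(\Lambda^r)^G\to H^2(G;\Lambda^{r-1})$ be the differential $d_2$ of the extension $\hG(\ell)\to\hG\to G$.

\begin{pr}\label{pinj}
For $1\leq r\leq d+1$, the composite
\[
(\Lambda^r)^G\xrightarrow{\ \partial\ }H^2(G;\Lambda^{r-1})\to H^2(G';\Sh^{r-1})
\]
is injective.
\end{pr}

\begin{proof}
Let $\omega$ be in the kernel. Extend it to an invariant form on $\gl_k(\OO/p)$ that vanishes whenever an argument is scalar. By invariance under $SL_k(\Fp)$,
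\[
\omega(a_1X_1,\dots,a_rX_r)=\sum_\sigma\phi_\sigma(a_1,\dots,a_r)\tr_\sigma(X_1,\dots,X_r)
\]
for $a_i\in\OO/p$ and $X_i\in\gl_k(\Fp)$. The coefficients are
\[
\phi_\sigma(a_1,\dots,a_r)=\omega(a_1E_{1,\sigma(1)},\dots,a_rE_{r,\sigma(r)}).
\]
If $\sigma(1)=1$, then $\tr_\sigma$ vanishes when $X_1$ is traceless. So it suffices to show that $\phi_\sigma=0$ when $j=\sigma(1)\neq1$.

\emph{Step 1: restriction to a cyclic group.} Let $u=1+(\ell/p)E_{1j}$, so that $u^p=1+\ell E_{1j}$. It generates a subgroup $C$ of order $p$ in $G'$.

We claim that the multiplication $(L^\vee)^{\otimes r}\to\Lambda^r$ has a $C$-equivariant section. If $\ell=p^2$, then $C$ acts trivially and this is clear. If $\ell=p\geq5$, then $(u-1)^3=0$ on $L$. So $L^\vee$ is a sum of $C$-modules $B_\alpha$ of dimension at most $3$. Then $\Lambda^r$ is a sum of tensor products of modules $\Lambda^aB_\alpha$ with $a\leq3<p$, and antisymmetrisation gives the section.

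Let $\theta\in H^1(\hG(\ell);L)$ be the tautological class. By the claim, $\omega=\tilde\omega_*(\theta^r)$ for a $C$-invariant linear form $\tilde\omega$ on $L^{\otimes r}$. In the spectral sequence of the extension restricted to $C$, the class $d_2\theta$ is, up to sign, that of the extension of $C$ by $L$. For a $C$-module $B$, identify $H^2(C;B)$ with $B^C/\mathrm{Nm}\,B$, where $\mathrm{Nm}=(u-1)^{p-1}$ is the norm. Since $u^p=1+\ell E_{1j}$, the extension class is represented by $E_{1j}$. The Leibniz rule now gives
\[
(\partial\omega)|_C=\pm[\omega(E_{1j},-,\dots,-)].
\]
By hypothesis, this $(r-1)$-linear form is therefore a norm in $\Sh^{r-1}$. So it vanishes on every tensor killed by $\mathrm{Nm}$.

\emph{Step 2: a tensor killed by the norm.} Consider $\xi=a_2E_{2,\sigma(2)}\otimes\dots\otimes a_rE_{r,\sigma(r)}$. If $\ell=p^2$, then $\mathrm{Nm}=0$. If $\ell=p$, then $u$ moves only the row index $j$ and the column index $1$, and each occurs once in $\xi$. So $(u-1)^3\xi=0$, and $\mathrm{Nm}\,\xi=0$ because $p\geq5$. In both cases we obtain
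\[
\phi_\sigma(1,a_2,\dots,a_r)=0 .
\]

\emph{Step 3: removing the first scalar.} Choose an index $v>r$. The form $\omega$ vanishes on $(E_{1v},a_2E_{2,\sigma(2)},\dots,a_rE_{r,\sigma(r)})$, because no argument has row index $v$. Conjugate this tuple by $1+bE_{vj}$, with $b\in\OO/p$. The first argument becomes $E_{1v}-bE_{1j}$. The $j$-th becomes $a_jE_{j,\sigma(j)}+ba_jE_{v,\sigma(j)}$. The others are unchanged.

Expand. The two terms in which $v$ occurs exactly once vanish, and the other two give
\[
\phi_\sigma(b,a_2,\dots,a_r)=\phi_\sigma(1,a_2,\dots,ba_j,\dots,a_r).
\]
The right-hand side is zero by Step 2.
\end{proof}

\subsection{Degeneration}

\begin{pr}\label{ponto}
The map $H^q(SL_k(\OO,\ell))\to\wH^q$ is onto for $q\leq d$.
\end{pr}

\begin{proof}
By the stability of $\wH^q$, the statement for $k+1$ implies the statement for $k$. So we may assume that $p\nmid k$.

Suppose that it fails, and take $q$ minimal. In \eqref{ess} at level $\ell$, the rows below $q$ then consist of permanent cycles. Let $r\geq2$ be minimal with $d_r\neq0$ on $\wH^q$, and put $t=q-r+1$. No earlier differential reaches the position $(r,t)$. So some $y\in\wH^q$ gives a non-zero element
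\[
z=d_ry\in(\Lambda^r)^G\otimes\wH^t .
\]

Let $\wC'$ be the truncation of $\wC$ to degrees $t,\dots,q$, and put $M^*=H^*(\hG(\ell);\wC')$. This is a graded $\Lambda$-module with a compatible action of $G$. Its spectral sequence has the rows $t,\dots,q$ of \eqref{ess}. Comparing through $\wC\leftarrow\tau^{\leq q}\wC\to\wC'$, we see that the rows below $q$ are again permanent cycles, and that again $d_ry=z$. We draw two conclusions.

First, the map $\wH^t[-t]\to\wC'$ sends $z$ to zero in $M^{q+1}$. This map induces a morphism of complexes of $G$-modules on derived $\hG(\ell)$-invariants. The differential $d_2$ of the hypercohomology spectral sequence of $G$ is natural. Hence
\begin{equation}\label{ezero}
(\partial\otimes1)z\in H^2(G;\Lambda^{r-1}\otimes\wH^t)\quad\text{maps to zero in}\quad H^2(G;M^q).
\end{equation}

Second, no differential ends in total degree $\leq q$. So, in degrees $\leq q$, $M$ is a free $\Lambda$-module. Its spaces of generators $B^i\subset\wH^i$, for $t\leq i\leq q$, are trivial $G$-modules, and $B^t=\wH^t$. Filter $M$ by the submodules generated in degrees $\leq i$. In degrees $\leq q$, this filtration is $G$-stable and splits over $\Lambda$. Therefore
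\[
N=(\Sh\otimes_\Lambda M)^q
\]
has a $G$-stable filtration with quotients $\Sh^{q-i}\otimes B^i$, whose first step is $\Sh^{r-1}\otimes\wH^t$. By Lemma~\ref{lH1}, the quotient of $N$ by this first step has no first $G'$-cohomology. Thus
\[
H^2(G';\Sh^{r-1}\otimes\wH^t)\to H^2(G';N)
\]
is injective.

The composite $\Lambda^{r-1}\otimes\wH^t\to M^q\to N$ factors through the first step. By \eqref{ezero}, the image of $(\partial\otimes1)z$ in $H^2(G';\Sh^{r-1})\otimes\wH^t$ is therefore zero. Proposition~\ref{pinj} gives $z=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tE}]
The map of Proposition~\ref{ponto} factors through $H^q(SL_k(\OO,p^s))$ for every $p^s\geq\ell$. So the edge map of \eqref{ess} is onto in degrees $\leq d$ at each such level. By multiplicativity, no differential leaves total degree $\leq d$. This proves (1).

Now let $p^s>\ell$. Restriction from level $\ell$ to level $p^s$ kills $\Lambda^1$, because $\hG(p^s)$ lies in the Frattini subgroup of $\hG(\ell)$. By (1), the quotient of $H^*(SL_k(\OO,\ell))$ by the ideal generated by $\Lambda^1$ is $\wH^*$ in degrees $\leq d$. So restriction induces an equivariant multiplicative section
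\[
\wH^*\to H^*(SL_k(\OO,p^s))
\]
of the edge map. Its $\Lambda$-linear extension is an isomorphism, by (1) at level $p^s$.
\end{proof}

\begin{rem}\label{rBMS}
Let $\OO=\Z[\zeta_p]$ with $p\geq5$. By \cite{BMS}, the $p$-part of $SK_1(\OO,p^s)$ is trivial for $s=1$. It is $\mu_p$ for $s\geq2$, with bijective transition maps. So $\wH^1\neq0$, whereas $H^1(SL_k(\OO,p))$ has no non-zero invariant class. The filtration in Theorem~\ref{tE}(1) therefore does not split equivariantly at level $p$.
\end{rem}

\end{document}
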